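# The thin-layer limit of gas–surface kinetics, and the Boltzmann equation with an arbitrary scattering kernel

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aoki, Giovangigli, Golse and Kosuge studied a half-space problem that formally supplies the boundary condition for the Boltzmann equation when the wall acts through a thin layer of potential and phonon collisions. We prove that it does. The result holds for the nonlinear equation, in any smooth bounded domain, for large data and for all times. The limiting boundary condition is an equality. The same method gives global renormalized solutions, with equality at the boundary, for every mass-conserving scattering kernel that preserves the Maxwellian of an isothermal wall. This settles a case left open by Mischler. Both results extend to variable wall temperature under explicit conditions.

## 1. Introduction

### Previous results

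**Deriving the boundary condition.** Boundary conditions for the Boltzmann equation are usually postulated. An alternative, going back to Cercignani [Ce], is to model the wall by a potential and a phonon collision operator, and let their range ε tend to zero.

This limit was taken formally by Brull, Charrier and Mieussens [BCM] and by Aoki, Giovangigli and Kosuge [AGK]. Aoki, Giovangigli, Golse and Kosuge [AGGK] proved that the resulting stationary linear half-space problem is well posed, for a single-well potential and a relaxation operator. To my knowledge, convergence of the ε-problem has not been proved. For a collisionless model, Zhang [Zh] derived specular reflection from magnetic confinement.

**Solving the limit problem.** Large-data solutions in bounded domains were constructed in [Ha, AC, AM], following DiPerna and Lions [DL]. For non-absorbing walls with nonlocal reflection, the traces of these solutions are only known to satisfy an inequality: the emitted distribution is at least the reflected one.

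Mischler [Mi] obtained equality for Maxwell's condition with constant temperature and accommodation coefficient. About general kernels he wrote: "We do not know whether our analysis can be adapted to such a general kernel." For the Cercignani–Lampis kernel, Chen [Ch] proved well-posedness locally in time.

### What is new

* **Theorems 1 and 2** justify the thin-layer limit. They cover all potentials and relaxation times of [AGGK], and also curved walls, multiple wells and general phonon kernels.
* **Theorem 3** gives global solutions with equality at the boundary for arbitrary isothermal scattering kernels. It also covers the Maxwell and Cercignani–Lampis conditions with any smooth wall temperature.

The common obstacle is that the Boltzmann equation must be renormalized, and renormalization does not commute with the wall operator. We use bounded renormalizations $\beta_K$ with $|\beta_K''(s)|\le 1/(Ks)$. The commutator is then at most $1/K$ times the entropy produced at the wall. So the renormalized solution satisfies the *linear* wall problem up to an $L^1$ error $O(1/K)$, and this estimate survives weak limits.

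The use of wall entropy production follows [Mi]. Truncations whose error is controlled by dissipation also appear in Fischer's work on reaction–diffusion systems [Fi]. Section 5 adapts the interior stability argument of [DL, Li].

## 2. Setting and results

### Notation

Let $\Omega\subset\mathbb R^3$ be smooth and bounded, with boundary $\Gamma$ and **inward** unit normal $n$. Let $d$ be the distance to $\Gamma$. Fix a collar $\{d\le d_0\}$ on which $x=y+d\,n(y)$, $y\in\Gamma$, are smooth coordinates, and write $v_n=v\cdot n(y)$ there. Fix $\chi\in C_c^\infty([0,d_0);[0,1])$ equal to $1$ near $0$.

The wall temperature $\theta>0$ is smooth, with minimum $\theta_-$ and maximum $\theta_+$. Extend it smoothly to $\overline\Omega$, with the same bounds and constant along normals in the collar. Put
$$M=(2\pi\theta)^{-3/2}e^{-|v|^2/2\theta},\qquad h(s)=s\log s-s+1,\qquad j(a,b)=(a-b)\log\frac ab,$$
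and $\langle v\rangle=(1+|v|^2)^{1/2}$. The collision operator is
$$Q(f)=Q^+(f)-Q^-(f)=\int B(v-v_*,\omega)\,(f'f'_*-ff_*)\,dv_*\,d\omega .$$
Here $B(z,\omega)$ is a Borel function of $|z|$ and $|z\cdot\omega|$ with $0\le B\le C\langle z\rangle$. Hard spheres are included.

### The layer model

We make two assumptions.

* **(W)** $W\in C^\infty(0,\infty)$, $W(0+)=+\infty$, $W(\infty)=0$, and $W'\in L^1(1,\infty)$.
* **(P)** $\sigma(y,\zeta,v,v_*)\ge0$ is Borel and symmetric in $(v,v_*)$, and $\int\sigma M_*\,dv_*\le\nu(\zeta)\langle v\rangle$ for some $\nu\in L^1\cap L^\infty(0,\infty)$.

For $0<\varepsilon\le1$ set $W_\varepsilon=\chi(d)W(d/\varepsilon)$ and $\sigma_\varepsilon=\varepsilon^{-1}\chi(d)\,\sigma(y,d/\varepsilon,v,v_*)$. The model is
$$T_\varepsilon f=Q(f)+P_\varepsilon f,\qquad T_\varepsilon=\partial_t+v\cdot\nabla_x-\nabla W_\varepsilon\cdot\nabla_v,\tag{1}$$
$$P_\varepsilon f=P_\varepsilon^+f-P_\varepsilon^-f=\int\sigma_\varepsilon\,(Mf_*-M_*f)\,dv_* .$$
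No boundary condition is imposed, since characteristics never reach $\Gamma$. The model of [AGK, AGGK] is the *relaxation model* $\sigma=\nu(\zeta)=1/\tau_{\rm ph}(\zeta)$.

With $E_\varepsilon=e^{-W_\varepsilon/\theta}M$, the entropy and the two dissipations are
$$H_\varepsilon(f)=\int E_\varepsilon\,h(f/E_\varepsilon),\qquad D^Q=\frac14\int B\,j(f'f'_*,ff_*),\qquad D^P=\frac12\int\sigma_\varepsilon\,j(Mf_*,M_*f).$$
These integrals are over all variables except time.

### Solutions

Let $T$ be $T_\varepsilon$ or $T_0=\partial_t+v\cdot\nabla_x$, and let $\mathcal O=(0,\tau)\times\Omega\times\mathbb R^3$. Characteristics in $\mathcal O$ are taken with their end points. A **solution** of $Tf=Q(f)+Pf$, where $P=P_\varepsilon$ or $0$, is a function $f\ge0$ such that for every $\tau$:

* $\sup_{t\le\tau}\int\langle v\rangle^2f<\infty$, and $Q^\pm(f)/(1+f)$ is integrable on each set $\mathcal O\cap\{|v|\le R\}$;
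* along almost every characteristic, $Q^\pm(f)$ is integrable and $f$ is absolutely continuous with derivative $Q(f)+Pf$.

This is the mild form of a renormalized solution [DL]. We use throughout the standard fact that $Tu\in L^1_{\rm loc}$ in distributions exactly when $u$ is locally absolutely continuous along almost every characteristic, with derivative in $L^1_{\rm loc}$. In particular the chain rule holds.

For $T=T_0$, the values at end points define the trace $\gamma f$. We write $\gamma_\pm f$ for its restrictions to $\pm v_n>0$, so $\gamma_-f$ is incident and $\gamma_+f$ is emitted. Suppose $u$ is bounded and $T_0u$ is integrable on each set $\mathcal O\cap\{|v|\le R\}$. Then
$$\int_{\mathcal O}T_0(u\varphi)=-\int v_n\,\gamma u\,\varphi\;dt\,dS\,dv,\qquad \varphi\in C_c^\infty((0,\tau)\times\overline\Omega\times\mathbb R^3).\tag{2}$$
Taking for $u$ a bounded renormalization of $f$ shows that $\gamma f$ is the trace in the sense of [Mi].

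### Scattering laws

For $y\in\Gamma$ let $d\mu=|v_n|M(y,v)\,dv$. A **scattering law** is a measurable family of positive linear operators $\Lambda=\Lambda_y:L^\infty(v_n<0)\to L^\infty(v_n>0)$ such that
$$\Lambda1=1,\qquad \int\Lambda\phi\,d\mu=\int\phi\,d\mu .$$
Every kernel satisfying Cercignani's positivity, normalization and reciprocity conditions defines one. Singular kernels are allowed.

Jensen's inequality holds for $\Lambda$, because a convex function is a countable supremum of affine ones. Also, $\Lambda$ extends to nonnegative measurable functions and commutes with increasing limits. The associated boundary value problem is
$$T_0f=Q(f),\qquad \gamma_+f=M\,\Lambda(\gamma_-f/M)\quad\text{a.e.}\tag{3}$$

The half-space problem of [AGGK] at $y\in\Gamma$ is written here for the ratio $U$ of the distribution function to $\mathcal E=e^{-W(\zeta)/\theta}M$. It reads
$$XU=\mathcal LU,\qquad X=v_n\partial_\zeta-W'(\zeta)\,\partial_{v_n},\qquad \mathcal LU=\int\sigma\,(U_*-U)\,M_*\,dv_* .\tag{4}$$
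Proposition 5 shows that bounded solutions of (4) define a scattering law $\Lambda^{\rm lay}$. It maps the incident values at $\zeta=\infty$ to the emitted ones.

### Main results

**Theorem 1 (thin-layer limit).** *Assume (W) and (P). Let $f_\varepsilon$ be solutions of (1) with $f_\varepsilon(0)\rightharpoonup f^0$ in $L^1$. Suppose that for every $\tau$, uniformly in $\varepsilon$,*
$$\sup_{t\le\tau}H_\varepsilon(f_\varepsilon(t))+\int_0^\tau(D^Q+D^P)\,dt\le C_\tau .\tag{5}$$
*Then every sequence $\varepsilon\to0$ has a subsequence along which:*

* *$f_\varepsilon(t)\rightharpoonup f(t)$ in $L^1(\Omega\times\mathbb R^3)$ for every $t\ge0$;*
* *$\int f_\varepsilon\psi\,dv\to\int f\psi\,dv$ strongly in $L^1((0,\tau)\times\Omega)$ whenever $|\psi(v)|\le C\langle v\rangle$.*

*The limit $f$ is a solution of (3) with $\Lambda=\Lambda^{\rm lay}$ and $f(0)=f^0$.*

**Theorem 2 (existence with uniform bounds).** *Assume (W), (P) and $\sup_\varepsilon H_\varepsilon(f^0_\varepsilon)<\infty$. Then (1) has global mass-conserving solutions with data $f_\varepsilon^0$ that satisfy (5), in each of the following cases.*

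*(a) The temperature $\theta$ is constant.*

*(b) $\sigma=\nu(\zeta)$, $W'\le\kappa\nu$ for some $\kappa\ge0$, and there are $s,A>0$ with*
$$\frac32\Big(\frac{\theta_+}{\theta_-}-1\Big)e^{A\|\nu\|_1}<\frac12\log(1+2sA\theta_-)-s\kappa .\tag{6}$$

Every $f^0$ of finite mass, energy and entropy is admissible: take $f^0_\varepsilon=f^0\mathbf 1_{d>\varepsilon}$. Case (a) contains the full setting of [AGGK].

Condition (6) holds for any $\kappa$ if the temperature variation is small (take $s=1$ and $A$ large). It holds for any temperature profile if $\kappa$ is small, in particular for repulsive potentials (take $A=1$ and $s$ large).

**Theorem 3 (arbitrary kernels).** *Let $\Lambda$ be a scattering law. Suppose either that $\theta$ is constant, or that for some $C_1$, almost all $y$ and all bounded $\phi\ge0$,*
$$\int(|v|^2-C_1|v_n|)\,\Lambda\phi\,d\mu\le\int(|v|^2+C_1|v_n|)\,\phi\,d\mu .\tag{7}$$
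*Then for every $f^0\ge0$ of finite mass, energy and entropy, problem (3) has a global mass-conserving solution with $f(0)=f^0$.*

Condition (7) says that the energy given to the gas is at most a constant times the normal momentum exchanged. It holds in the following cases, for every $\theta$.

* **Maxwell's condition** with any measurable accommodation coefficient in $[0,1]$. Indeed (7) holds for specular and for diffuse reflection.
* **The Cercignani–Lampis kernel** with constant coefficients $\alpha_n\in(0,1]$ and $\alpha_t\in[0,2]$. Given an incident velocity $v'$, the mean emitted $|v|^2$ is at most $|v'|^2+4\theta$, and the mean emitted $v_n$ is at least $(\pi\alpha_n\theta/2)^{1/2}$.

## 3. Tools

### The truncation

For integers $K\ge1$ define
$$\beta_K(0)=0,\qquad\beta_K'(s)=\big(1-K^{-1}\log_+s\big)_+ .$$
Both $\beta_K$ and $\beta_K'$ increase with $K$, and
$$0\le s\beta_K'(s)\le\beta_K(s)\le e^K,\qquad 0\le s-\beta_K(s)\le h(s)/K .\tag{8}$$
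Since $h''=1/s$ and $-1/(Ks)\le\beta_K''\le0$,
$$-\beta_K\quad\text{and}\quad\beta_K+h/K\quad\text{are convex.}\tag{9}$$

For $L>1$, distinguishing the cases $a\le Lb$ and $a>Lb$ gives
$$a\le Lb+j(a,b)/\log L .\tag{10}$$

Put $b_K(s,s_*)=\beta_K(s)+\beta_K'(s)(s_*-s)-\beta_K(s_*)$, which is nonnegative by concavity. As a function of $\log s$, $\beta_K'$ is $1/K$-Lipschitz. Together with (8) and (10), this gives
$$b_K(s,s_*)+b_K(s_*,s)\le\frac{j(s,s_*)}K,\qquad b_K(s,s_*)\le(1+L)e^K+\frac{j(s,s_*)}{\log L}.\tag{11}$$

### Weak compactness

"Weakly compact" means relatively weakly compact in $L^1$. We use two consequences of the Dunford–Pettis theorem.

* A nonnegative sequence is weakly compact if, for every $L$, it is dominated by a weakly compact sequence plus a term of norm at most $C/\log L$.
* Weak $L^1$ convergence is preserved under multiplication by a bounded sequence converging locally in measure.

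### Entropy bounds

Young's inequality $ab\le h(a)+e^b-1$ gives, uniformly in $\varepsilon$,
$$\int(1+|v|^2+|W_\varepsilon|)f\le C(1+H_\varepsilon(f)),\qquad\int\langle v\rangle f\le\delta H_\varepsilon(f)+C_\delta .\tag{12}$$
The same holds for the entropy $F$ relative to a fixed multiple of $e^{-(|v|^2/2+W_\varepsilon)/\theta_-}$. Hence $1+F$ and $1+H_\varepsilon$ are comparable. A bound on either makes $\langle v\rangle f$ weakly compact. All of this also holds with the potential set to zero.

### Velocity averaging

We use the following theorem [DLM, PS]. Let $\phi_k$ be bounded in $L^\infty$, and let $T_0\phi_k=A_k+\operatorname{div}_vA_k'$ with $A_k,A_k'$ bounded in $L^1_{\rm loc}$. Then $\int\phi_k\psi\,dv$ is relatively compact in $L^1_{\rm loc}$ for each $\psi\in C_c^\infty(\mathbb R^3)$.

## 4. The half-space problem

Fix $y\in\Gamma$. The field $X$ is divergence free, its flow is complete, and $X\mathcal E=0$. Write $L^1(\mathcal E)=L^1(\mathcal E\,d\zeta\,dv)$. By (P), $\mathcal L$ maps $L^\infty$ into $L^1(\mathcal E)$, and $\int\mathcal LU\,M\,dv=0$.

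**Lemma 4.** *Let $U$ be bounded with $XU\in L^1(\mathcal E)$. Then $U(\zeta,\cdot)$ has a limit $U^\infty$ in $L^1_{\rm loc}$ as $\zeta\to\infty$, and*
$$\int XU\,\mathcal E\,d\zeta\,dv=\int v_nU^\infty M\,dv .\tag{13}$$

*Proof.* Fix $\delta>0$. For $|v_n|>\delta$ and large $\zeta$, let $w(\zeta,v)$ be $v$ with its normal component replaced by $\operatorname{sgn}(v_n)(v_n^2-2W(\zeta))^{1/2}$. Changing variables gives, for large $R$,
$$\int_R^\infty\!\!\int_{|v_n|>\delta}\big|\partial_\zeta[U(\zeta,w(\zeta,v))]\big|\,d\mu\,d\zeta\le\|XU\|_{L^1(\mathcal E)} .$$
Since $w(\zeta,\cdot)$ tends to the identity in $C^1$ on $\{|v_n|>\delta\}$ and $U$ is bounded, the limit exists.

The flux $\int v_nU\mathcal E\,dv$ has $\zeta$-derivative $\int XU\,\mathcal E\,dv$. It vanishes at $\zeta=0$ because $W(0+)=\infty$. This gives (13). ∎

Write $U^\infty_\pm$ for the restrictions of $U^\infty$ to $\pm v_n>0$.

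**Proposition 5.** *For each bounded $\phi$, problem (4) has a bounded solution with $U_-^\infty=\phi$. The function $\Lambda^{\rm lay}\phi:=U^\infty_+$ depends only on $\phi$, and $\Lambda^{\rm lay}$ is a scattering law. Moreover, if $U$ is bounded and $XU=\mathcal LU+e$ with $e\in L^1(\mathcal E)$, then*
$$\|U_+^\infty-\Lambda^{\rm lay}U_-^\infty\|_{L^1(\mu)}\le\|e\|_{L^1(\mathcal E)} .\tag{14}$$

*Proof.* If $XU=\mathcal LU+e$, then $X|U|\le\mathcal L|U|+|e|$. Applying (13) to $|U|$ gives
$$\|U^\infty_+\|_{L^1(\mu)}\le\|U^\infty_-\|_{L^1(\mu)}+\|e\|_{L^1(\mathcal E)} .\tag{15}$$

For existence, assume by linearity that $\phi$ is Borel with $0\le\phi\le1$. Write $\mathcal L=\mathcal L^+-\lambda$, where $\lambda=\int\sigma M_*\,dv_*$. Let $Z_s$ be the trajectory of $X$ with $Z_0=z$. Starting from $U^0=0$, define
$$U^{i+1}(z)=\phi(v^{\rm in})\,e^{-\int_{-\infty}^0\lambda(Z_r)dr}+\int_{-\infty}^0e^{-\int_s^0\lambda(Z_r)dr}\,(\mathcal L^+U^i)(Z_s)\,ds .$$
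The first term is present only if the trajectory comes from $\zeta=\infty$ with an asymptotic velocity $v^{\rm in}$ such that $v^{\rm in}_n<0$.

Since $\mathcal L^+1=\lambda$, the iterates increase and stay in $[0,1]$. Their limit satisfies the same integral equation, and hence (4). Along incoming trajectories $\lambda$ is integrable at $-\infty$, because $\nu\in L^1$. Thus $U_-^\infty=\phi$.

Applying (15) to differences shows that $\Lambda^{\rm lay}$ is well defined and linear, and proves (14). The construction gives positivity and measurability in $y$. The solution $U=1$ gives $\Lambda^{\rm lay}1=1$, and (13) gives conservation of flux. ∎

**Reciprocity.** Suppose $\sigma$ is invariant under $(v,v_*)\mapsto(-v,-v_*)$. Let $U,\tilde U$ be solutions with data $\phi,\tilde\phi$. Applying (13) to $U(\zeta,v)\tilde U(\zeta,-v)$ gives Cercignani's reciprocity relation
$$\int\Lambda^{\rm lay}\phi(v)\,\tilde\phi(-v)\,d\mu=\int\Lambda^{\rm lay}\tilde\phi(v)\,\phi(-v)\,d\mu .$$

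**Example: Maxwell's condition.** Let $W$ be nonincreasing and zero on $[1,\infty)$. Let $\sigma=\nu_0(\zeta)|v_n||v_{*n}|$, with $\nu_0\ge0$ bounded, integrable and supported in $[1,\infty)$. Let $\bar\phi$ be the $\mu$-average of $\phi$, and put $c=\int|v_n|M\,dv$.

Transport $\phi-\bar\phi$ along trajectories with damping rate $\lambda=c\,\nu_0|v_n|$. The resulting function is annihilated by $\mathcal L^+$, so adding $\bar\phi$ gives a solution of (4). Hence
$$\Lambda^{\rm lay}\phi(v)=(1-\alpha)\,\phi(v-2v_nn)+\alpha\,\bar\phi,\qquad\alpha=1-e^{-2c\|\nu_0\|_1}.$$
Theorems 1 and 2 therefore also derive Maxwell's condition, for every $\alpha\in[0,1)$.

## 5. Compactness in the interior

We treat three situations together. Each has potentials $V_k$ and phonon kernels $\sigma_k$, with limits $V$ and $\sigma_\infty$.

* **(I)** $\varepsilon$ is fixed, $V_k=V=W_\varepsilon$, $\sigma_k=\min(\sigma_\varepsilon,k)$, and $\sigma_\infty=\sigma_\varepsilon$.
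* **(II)** $\varepsilon_k\to0$, $V_k=W_{\varepsilon_k}$, $\sigma_k=\sigma_{\varepsilon_k}$, and $V=\sigma_\infty=0$.
* **(III)** All potentials and phonon kernels vanish.

Form $T_k,P_k,E_k,H_k$ from $(V_k,\sigma_k)$, and $T,P,E$ from $(V,\sigma_\infty)$. In this section "local" refers to compact subsets of $[0,\tau]\times\Omega\times\mathbb R^3$. In all three cases $E_k\to E$ locally uniformly, and $\nabla V_k\to\nabla V$ in $L^1_{\rm loc}$ by (W).

Let $f_k$ be solutions of $T_kf_k=Q_k+P_kf_k$, where $Q_k$ is the collision integral of $f_k$ with kernel $\eta_kB$. The factors $\eta_k(t,x,v,v_*,\omega)\in[0,1]$ have the collision symmetries and tend to $1$ locally in measure. No boundary condition is assumed.

Put
$$g_k=\frac{f_k}{E_k},\qquad c_k=T_k\log E_k=\Big(\frac{|v|^2/2+V_k}{\theta}-\frac32\Big)\frac{v\cdot\nabla\theta}{\theta},$$
and let $c$ be the locally uniform limit of $c_k$. The chain rule gives
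$$T_k\beta_K(g_k)=S_k^K+\beta_K'(g_k)\frac{P_kf_k}{E_k},\qquad S_k^K=\beta_K'(g_k)\frac{Q_k-c_kf_k}{E_k}.\tag{16}$$

**Proposition 6.** *Suppose the $f_k$ satisfy (5), with the kernels $\eta_kB$ and $\sigma_k$. Then the following hold along a subsequence.*

*(a) $f_k\to f$ in the two senses of Theorem 1, and $f$ is a solution of $Tf=Q(f)+Pf$. The entropy and the time-integrated dissipations are lower semicontinuous along the subsequence.*

*(b) For every $K$, $\beta_K(g_k)$ has a weak-∗ limit $u_K$. In cases (II) and (III),*
$$E_kS^K_k\rightharpoonup M\,T_0u_K\ \text{ in }L^1(\mathcal O),\qquad \gamma u_K\uparrow\gamma f/M\ \text{ a.e. as }K\to\infty .$$

*Proof.* We fix $\tau$ and take diagonal subsequences without comment.

**Step 1: weak compactness.** The sequence $\langle v\rangle f_k$ is weakly compact, and we may assume $f_k\rightharpoonup f$. By (8),
$$\|f_k(t)-E_k\beta_K(g_k(t))\|_{L^1}\le C_\tau/K .\tag{17}$$

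Let $m_k=\int\langle v\rangle f_k\,dv$ and $m=\int\langle v\rangle f\,dv$. By (10) and (5), there are $r_k\ge0$ bounded in $L^1(\mathcal O)$ such that
$$Q_k^-\le C\langle v\rangle m_kf_k,\qquad Q_k^+\le LQ_k^-+\frac{r_k}{\log L},\qquad P_k^+f_k\le LP_k^-f_k+\frac{r_k}{\log L}.$$
Also $\beta_K'(g_k)f_k\le e^KE_k$, and $(1+|c_k|)E_k$ is bounded by a fixed Gaussian. So $\beta_K'(g_k)Q_k^\pm$ and $\beta'_K(g_k)|c_k|f_k$ are weakly compact in $L^1(\mathcal O)$.

In case (I) the same is true of $\beta_K'(g_k)P_k^\pm f_k$. In case (II),
$$\int_{d>\delta}\beta_K'(g_k)P_k^\pm f_k\le CLe^K\int_{\delta/\varepsilon_k}^\infty\nu+\frac C{\log L},$$
so these terms tend to zero in $L^1_{\rm loc}$.

**Step 2: velocity averages.** By (16) and Step 1, the averaging theorem applies to $\beta_K(g_k)$. By density it applies to the weights $E\psi$ with $\psi$ bounded and compactly supported. Estimate (17) and the weak compactness of $\langle v\rangle f_k$ then give strong $L^1$ convergence of $\int f_k\psi\,dv$ for $|\psi|\le C\langle v\rangle$. In particular we may assume $m_k\to m$ in $L^1$ and almost everywhere.

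**Step 3: products.** For $\delta>0$ let $a_k=(1+\delta m_k)^{-1}$ and $a=(1+\delta m)^{-1}$. We claim that $a_k\langle v\rangle\langle v_*\rangle f_kf_{k*}$ is weakly compact. Its integral over the set where $f_k+|v|>L$ is at most
$$\delta^{-1}\int\langle v\rangle f_k\,\mathbf 1_{f_k+|v|>L},$$
which is uniformly small for large $L$. The same holds in $v_*$, and the remaining part is bounded with bounded support. This proves the claim.

Testing against products $\varphi(t,x)\psi_1(v)\psi_2(v_*)$ and using Step 2 identifies the limit. Therefore
$$a_k\eta_kBf_kf_{k*}\rightharpoonup aBff_*\quad\text{in }L^1(dt\,dx\,dv\,dv_*\,d\omega).$$
The collisional change of variables gives the same for $f_k'f_{k*}'$. Hence $a_kQ_k^\pm\rightharpoonup aQ^\pm(f)$.

The function $j$ is convex, lower semicontinuous and homogeneous of degree one, and $a_k\le1$. Letting $\delta\to0$ gives lower semicontinuity of $\int D^Q\,dt$. By (10),
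$$Q^+(f)\le2Q^-(f)+r\le C\langle v\rangle mf+r,\qquad r\in L^1(\mathcal O).\tag{18}$$
This gives the required integrability of $Q^\pm(f)/(1+f)$.

In case (I), (P) shows that $\langle v\rangle f\mapsto\sigma_\varepsilon M_*f$ is a bounded linear map between $L^1$ spaces. Thus $\sigma_kM_*f_k\rightharpoonup\sigma_\varepsilon M_*f$. This gives $P_k^\pm f_k\rightharpoonup P^\pm f$ and lower semicontinuity of $\int D^P\,dt$.

**Step 4: removing the truncation.** Set
$$G_k^\pm=Q_k^\pm+P_k^\pm f_k+(c_k)_\mp f_k ,$$
omitting $P_k$ in case (II). Define $G^\pm$ in the same way from $f$. Then $a_kG_k^\pm\rightharpoonup aG^\pm$ locally.

Let $\overline G_K^\pm$ be the weak limit of $\beta_K'(g_k)G_k^\pm$ in $L^1(\mathcal O)$. Passing to the limit in (16) gives
$$E\,Tu_K=\overline G_K^+-\overline G_K^- .\tag{19}$$
This proves the first assertion in the display of (b). By (17), $u_K\uparrow g:=f/E$. By (8) and Step 2,
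$$\overline G_K^-\le\ell Eu_K,\qquad \ell=C\langle v\rangle(1+m)+|c| .$$

The function $a(G^\pm-\overline G_K^\pm)$ is the local weak limit of $(1-\beta_K'(g_k))\,a_kG_k^\pm\ge0$. The first factor is at most $\min(1,K^{-1}\log_+g_k)$. It therefore tends to zero locally in measure as $K\to\infty$, uniformly in $k$. The second factor is locally equi-integrable. Hence $\overline G_K^\pm\uparrow G^\pm$ almost everywhere.

**Step 5: convergence along characteristics.** By Fubini's theorem, almost every characteristic, parametrized by $t\in[t_0,t_1]$, has these properties:

* $\ell$, $r$, $P^+f$ and all $\overline G_K^\pm$ are integrable on it;
* $E$ is bounded above and away from zero on it;
* all $u_K$ are absolutely continuous on it;
* at almost every time, $g$ is finite and the relations of Steps 3 and 4 hold.

By (19), $u_K\exp\int_{t_0}^t\ell$ is nondecreasing. So for each $t'<t_1$, the functions $u_K$ are bounded on $[t_0,t']$ uniformly in $K$. It follows that $G^-$ is integrable on $[t_0,t']$, and then by (19) so is $G^+$. Hence $u_K\to g$ uniformly there, and $E\dot g=G^+-G^-$.

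By (18), $G^+\le C\ell f+r+P^+f$. Gronwall's lemma shows that $g$ is bounded on $[t_0,t_1)$. Therefore $G^\pm$ are integrable on all of $[t_0,t_1]$, and $u_K\uparrow g$ uniformly on this closed interval. So $f$ is a solution, and the traces converge as stated.

**Step 6: fixed times.** For $\varphi\in C_c^\infty(\Omega\times\mathbb R^3)$, the functions $t\mapsto\int\beta_K(g_k)\varphi\,dx\,dv$ are equicontinuous, by (16) and Step 1. So $\beta_K(g_k(t))\to u_K(t)$ weakly-∗ for every $t$. With (17) and Step 5, this gives $f_k(t)\rightharpoonup f(t)$. Lower semicontinuity of the entropy follows from the joint convexity of $(f,E)\mapsto E\,h(f/E)$. ∎

## 6. Proof of Theorem 1

Apply Proposition 6 in case (II), with $\eta_k=1$. Only the boundary condition remains to be proved. Fix $\tau$ and $K$, and write $g_\varepsilon=f_\varepsilon/E_\varepsilon$ and $\phi_\varepsilon=\beta_K(g_\varepsilon)$.

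**Step 1: the truncated equation is almost linear in the layer.** We have $P_\varepsilon f_\varepsilon/E_\varepsilon=\varepsilon^{-1}\chi\,\mathcal Lg_\varepsilon$. By the definition of $b_K$, equation (16) becomes
$$T_\varepsilon\phi_\varepsilon=S^K_\varepsilon+\frac\chi\varepsilon\,(\mathcal L\phi_\varepsilon+\tilde e_\varepsilon),\qquad \tilde e_\varepsilon=\int\sigma\,b_K(g_\varepsilon,g_{\varepsilon*})\,M_*\,dv_*\ge0 .\tag{20}$$

Use the coordinates $x=y+\varepsilon\zeta n(y)$. Then $dx=\varepsilon J\,dS\,d\zeta$, where $J=J(y,\varepsilon\zeta)$ is bounded and tends to $1$ pointwise. Let $U_\varepsilon$ and $e_\varepsilon$ be $\phi_\varepsilon$ and $J\chi\tilde e_\varepsilon$ in these coordinates, extended by zero for $\varepsilon\zeta>d_0$. In this section $L^1(\mathcal E)$ includes integration in $(t,y)$. Note that $E_\varepsilon/\mathcal E\to1$ uniformly on the collar.

Symmetrizing in $(v,v_*)$ and using the first inequality in (11) gives
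$$\int e_\varepsilon E_\varepsilon\,dt\,dS\,d\zeta\,dv\le\frac1K\int_0^\tau D^P\,dt\le\frac{C_\tau}K .$$
The second inequality in (11) gives
$$e_\varepsilon\le C(1+L)e^K\nu(\zeta)\langle v\rangle+\frac{r_\varepsilon}{\log L},$$
with $r_\varepsilon$ bounded in $L^1(\mathcal E)$. So $e_\varepsilon$ is weakly compact in $L^1(\mathcal E)$. Along a subsequence,
$$U_\varepsilon\overset{*}\rightharpoonup U,\qquad e_\varepsilon\rightharpoonup e,\qquad\|e\|_{L^1(\mathcal E)}\le C_\tau/K .\tag{21}$$

**Step 2: a test function on both scales.** Take $\varphi\in C_c^\infty((0,\tau)\times\overline\Omega\times\mathbb R^3)$ supported in the collar. Take a smooth $\xi(\zeta)$ that vanishes near $0$ and equals a constant $\xi_\infty$ for large $\zeta$. Testing (20) against $\xi(d/\varepsilon)\varphi$ gives
$$\begin{aligned}0={}&\int_{\mathcal O}\xi(d/\varepsilon)\Big[\phi_\varepsilon T_0\varphi+S_\varepsilon^K\varphi-\chi'(d)\,W(d/\varepsilon)\,\phi_\varepsilon\,\partial_{v_n}\varphi\Big]\\
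&+\int\Big\{JU_\varepsilon\Big[\xi'v_n\varphi-\chi\xi W'\partial_{v_n}\varphi+\chi\xi M\mathcal L(\varphi/M)\Big]+e_\varepsilon\xi\varphi\Big\}\,dt\,dS\,d\zeta\,dv .\end{aligned}$$

Consider the first line. The factor $\chi'(d)W(d/\varepsilon)$ tends to zero uniformly. The function $\xi(d/\varepsilon)\varphi/E_\varepsilon$ is bounded and tends pointwise to $\xi_\infty\varphi/M$. By Proposition 6(b), the line tends to $\xi_\infty\int_{\mathcal O}T_0(u_K\varphi)$.

In the second line, the square bracket converges pointwise. It is dominated by the integrable function $C(|\xi'|+|\xi W'|+\nu)\langle v\rangle M$. The function $\xi\varphi/\mathcal E$ is bounded and converges pointwise. Using (21) and (2), we obtain
$$\xi_\infty\int v_n\,\gamma u_K\,\varphi\,dt\,dS\,dv=\int\big[U\,X(\xi\varphi)+(\mathcal LU+e)\,\xi\varphi\big]\,dt\,dS\,d\zeta\,dv,\tag{22}$$
where $\varphi$ is now evaluated at $x=y$.

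**Step 3: matching.** First take $\xi_\infty=0$. Then (22) shows that $XU=\mathcal LU+e$ for almost every $(t,y)$.

Next take $\xi_\infty=1$. The right side of (22) is now $\int X(U\xi\varphi)$. By (13), applied to $U\xi\varphi/\mathcal E$, it equals $\int v_nU^\infty\varphi$. Hence $U^\infty=\gamma u_K$. Estimates (14) and (21) give
$$\int_0^\tau\!\!\int_\Gamma\big\|\gamma_+u_K-\Lambda^{\rm lay}\gamma_-u_K\big\|_{L^1(\mu)}\,dS\,dt\le\frac{C_\tau}K .\tag{23}$$

**Step 4: the limit $K\to\infty$.** By (23), $\gamma_+u_K-\Lambda^{\rm lay}\gamma_-u_K\to0$ almost everywhere along a subsequence of $K$. By Proposition 6(b) and monotone convergence,
$$\gamma_+u_K\uparrow\gamma_+f/M<\infty,\qquad\Lambda^{\rm lay}\gamma_-u_K\uparrow\Lambda^{\rm lay}(\gamma_-f/M).$$
The two limits are therefore equal almost everywhere. ∎

## 7. Proof of Theorem 2

### Approximate solutions

Fix $\varepsilon$. Put $\overline E=e^{-(|v|^2/2+W_\varepsilon)/\theta_+}$, so that $T_\varepsilon\overline E=0$, and let $z=f/\overline E$. Use the kernels $\sigma_k=\min(\sigma_\varepsilon,k)$ and $\eta_kB$, where
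$$\eta_k=\frac{\mathbf 1_{|v|^2+|v_*|^2\le k^2}}{1+(z+z_*+z'+z_*')/k}.\tag{24}$$
The map $z\mapsto(Q_k+P_kf)/\overline E$ is globally Lipschitz on the positive cone of $L^\infty$, and it is bounded below by $-C_kz$.

Take as initial datum $f^0_\varepsilon/\overline E$ truncated to $[1/k,k]$. These data converge in $L^1$ and in entropy, by dominated convergence. Picard iteration along characteristics gives a global solution $f_k$, with $z$ bounded above and away from zero on bounded time intervals. This justifies the computations below.

Mass is conserved, so $\eta_k\to1$ locally in measure. By Proposition 6 in case (I), it suffices to prove (5) for $f=f_k$, for large $k$, with a constant independent of $k$ and $\varepsilon$.

### Case (a)

Here $T_\varepsilon E_\varepsilon=0$, so $\frac d{dt}H_\varepsilon+D^Q+D^P=0$. This gives (5).

### Case (b)

For large $k$ we have $P_kf=\nu_\varepsilon(\rho M-f)$, where $\rho=\int f\,dv$ and $\nu_\varepsilon=\varepsilon^{-1}\chi(d)\nu(d/\varepsilon)$. Let $c_*$ be the right side of (6), and set
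$$w(\zeta)=\exp\Big(A\int_0^\zeta\nu\Big),\qquad q=\frac{3}{2c_*}\Big(\frac{\theta_+}{\theta_-}-1\Big),\qquad N=\int\nu_\varepsilon\rho\,dx .$$
Condition (6) says that $c_*>0$ and $q\,w(\infty)<1$.

Let $F$ be the entropy relative to $e^{-(|v|^2/2+W_\varepsilon)/\theta_-}$. This weight is annihilated by $T_\varepsilon$, so
$$\frac{dF}{dt}+D^Q+D^P=\int\Big(\frac1{\theta_-}-\frac1\theta\Big)\frac{|v|^2}2\,\nu_\varepsilon(\rho M-f)\le q\,c_*N .\tag{25}$$

To bound $N$, use the collision invariant
$$\Phi=\chi(d)\,w(d/\varepsilon)\,v_n+\int_0^d\chi(r)\,w(r/\varepsilon)\,\nu_\varepsilon(r)\,dr .$$
It satisfies $|\Phi|\le C\langle v\rangle$ uniformly in $\varepsilon$. The transport derivative of its second term cancels the friction term
$$\int\Phi\,P_kf\,dv=-\chi w\nu_\varepsilon\int v_nf\,dv .$$
Using $w'=A\nu w$, $W'\le\kappa\nu$ and (12), we get
$$\frac d{dt}\int\Phi f\ge\int w\,\nu_\varepsilon\,(Av_n^2-\kappa)f-C(1+F).\tag{26}$$
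The force term in this computation is integrable. Indeed $W'$ is bounded above and $W'e^{-W/\theta_+}$ has a bounded primitive, so $|W'|e^{-W/\theta_+}$ is integrable near $0$.

Since $\int e^{-sAv_n^2}M\,dv=(1+2sA\theta)^{-1/2}$, Gibbs' variational inequality gives
$$sA\int v_n^2f\,dv+\int f\log\frac f{\rho M}\,dv\ge\frac\rho2\log(1+2sA\theta_-).$$
Moreover $0\le\int f\log(f/\rho M)\,dv\le\int j(f,\rho M)\,dv$, and $D^P=\int\nu_\varepsilon\,j(f,\rho M)$. So (26) yields
$$s\frac d{dt}\int\Phi f\ge c_*N-w(\infty)D^P-C(1+F).$$
Combining this with (25),
$$\frac d{dt}\Big(F-qs\int\Phi f\Big)+D^Q+\big(1-q\,w(\infty)\big)D^P\le C(1+F).$$
By (12), $qs\,|\int\Phi f|\le F/2+C$. Gronwall's lemma now gives (5). ∎

## 8. Proof of Theorem 3

**Step 1: approximate solutions.** Write $g=f/M$. Use (24) with $z=g$, and set $g=0$ for $|v|>k$. For $|v|\le k$, solve $T_0f=Q_k$ with initial datum $f^0/M$ truncated to $[1/k,k]$ and boundary condition
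$$\gamma_+g=\hat g:=\Big(1-\frac1k\Big)\Lambda\gamma_-g+\frac1k .$$

For $|v|\le k$ the equation has the form $T_0g+C_kg=\mathcal N(g)$. Here $\mathcal N$ is nonnegative and globally Lipschitz on the positive cone of $L^\infty$. Given bounded nonnegative $g$ and $\phi$, solve
$$T_0\tilde g+C_k\tilde g=\mathcal N(g),\qquad\gamma_+\tilde g=(1-1/k)\Lambda\phi+1/k$$
along straight lines. In the $L^\infty$ norm with weight $e^{-\alpha t}$, the map $(g,\phi)\mapsto(\tilde g,\gamma_-\tilde g)$ has Lipschitz constant at most $1-1/k+C_k'/\alpha$. It is a contraction for large $\alpha$.

This gives a global solution $g_k$. On bounded time intervals, $g_k$ and its traces are bounded above and away from zero for $|v|\le k$.

**Step 2: entropy production at the wall.** We drop the index $k$ on $g$ and $f$, and write $[\psi]=\int\gamma_+\psi\,d\mu-\int\gamma_-\psi\,d\mu$. Since $h(1)=0$, Jensen's inequality gives
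$$I_k:=(1-1/k)\,\Lambda h(\gamma_-g)-h(\hat g)\ge0 .$$
This is the density of the Darrozès–Guiraud information. Because $\Lambda$ preserves integrals,
$$[h(g)]=-R_k+o(1),\qquad R_k=\int I_k\,d\mu+\frac1k\int h(\gamma_-g)\,d\mu+\int_{|v|>k}h(\hat g)\,d\mu,$$
$$[g]=O(1/k)-\frac1k\int\gamma_-g\,d\mu-\int_{|v|>k}\hat g\,d\mu .\tag{27}$$
The terms $o(1)$ and $O(1/k)$ do not depend on $g$.

Let $F$ be the entropy relative to $\underline M=(2\pi\theta_+)^{-3/2}e^{-|v|^2/2\theta_-}$. Then $\log(M/\underline M)=p(x)|v|^2+p_0(x)$, with $p$ and $p_0$ bounded and nonnegative. The entropy identity is
$$\frac{dF}{dt}+D^Q+\int_\Gamma R_k\,dS=o(1)+\int_\Gamma\big(p\,[\,|v|^2g\,]+p_0\,[g]\big)\,dS .$$
If $\theta$ is constant, then $p=p_0=0$.

Otherwise take $k\ge C_1$, so that $|v|^2-C_1|v_n|\ge0$ for $|v|>k$. Then (7) gives
$$[\,|v|^2g\,]\le C_1\int v_n^2\,\gamma f\,dv+C/k ,$$
and (27) gives $[g]\le C/k$. Testing the equation with the collision invariant $\chi(d)v_n$ gives
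$$\int_\Gamma\!\int v_n^2\,\gamma f\,dv\,dS\le\frac d{dt}\int\chi v_nf+C(1+F).$$

In both cases, (12) and Gronwall's lemma yield
$$\sup_{t\le\tau}F+\int_0^\tau\Big(D^Q+\int_\Gamma R_k\,dS\Big)dt\le C_\tau .\tag{28}$$
In particular the mass is bounded, so $\eta_k\to1$ locally in measure. Proposition 6, in case (III), gives a solution $f$ of $T_0f=Q(f)$ with $f(0)=f^0$.

**Step 3: the boundary condition.** Apply Jensen's inequality to each of the two convex functions in (9). Since $\beta_K(1)=1$, this gives
$$0\le\beta_K(\hat g_k)-\Big(1-\frac1k\Big)\Lambda\beta_K(\gamma_-g_k)-\frac1k\le\frac{I_k}K .$$
The function $\beta_K$ is bounded, and $\gamma_+g_k=\hat g_k$ for $|v|\le k$. So (28) implies
$$\limsup_{k\to\infty}\big\|\beta_K(\gamma_+g_k)-\Lambda\beta_K(\gamma_-g_k)\big\|_{L^1(dt\,dS\,d\mu)}\le C_\tau/K .$$

By (2) and Proposition 6(b), $\beta_K(\gamma g_k)\to\gamma u_K$ weakly-∗. By Jensen's inequality, $\Lambda$ is bounded on $L^2(dt\,dS\,d\mu)$, and hence weakly continuous. Therefore (23) holds with $\Lambda$ in place of $\Lambda^{\rm lay}$. Step 4 of Section 6 gives the equality in (3).

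**Step 4: conservation of mass.** For $L>e$ we have $s\le L+h(s)/(\log L-1)$. By (27) and (28),
$$\int_0^\tau\!\!\int_\Gamma\big|[g_k]\big|\,dS\,dt\le L\cdot o(1)+\frac{C_\tau}{\log L-1}.$$
Let $k\to\infty$ and then $L\to\infty$. The net mass flux through the wall tends to zero. Since $f_k(t)\rightharpoonup f(t)$ for every $t$, the limit conserves mass. ∎

## 9. Scope of the results

Theorem 1 gives convergence along subsequences and no rate. Uniqueness is not available for renormalized solutions, and a recent preprint [OA] reports that it fails on the torus.

For variable temperature, the bound (5) is proved only in case (b) of Theorem 2, although Theorem 1 applies whenever (5) holds. Potentials corrugated along the wall at scale $\varepsilon$, and collision kernels without angular cutoff, are not treated.
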